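\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\ch{\operatorname{ch}\nolimits}
\def\Coh{\operatorname{Coh}\nolimits}
\def\End{\operatorname{End}\nolimits}
\def\Ext{\operatorname{Ext}\nolimits}
\def\GL{\operatorname{GL}\nolimits}
\def\Hom{\operatorname{Hom}\nolimits}
\def\Ind{\operatorname{Ind}\nolimits}
\def\MF{\operatorname{MF}\nolimits}
\def\Res{\operatorname{Res}\nolimits}
\def\Spec{\operatorname{Spec}\nolimits}
\def\pr{\operatorname{pr}\nolimits}
\def\tr{\operatorname{tr}\nolimits}
\def\nil{{\mathrm{nil}}}
\def\mModgr{\operatorname{\!-modgr}\nolimits}
\def\Gsl{{\mathfrak{sl}}}
\def\Gg{{\mathfrak{g}}}
\def\Gk{{\mathfrak{k}}}
\def\Gl{{\mathfrak{l}}}
\def\Gp{{\mathfrak{p}}}
\def\Gt{{\mathfrak{t}}}
\def\Gu{{\mathfrak{u}}}
\def\CC{{\mathcal{C}}}
\def\CD{{\mathcal{D}}}
\def\CF{{\mathcal{F}}}
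\def\CL{{\mathcal{L}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CO{{\mathcal{O}}}
\def\CP{{\mathcal{P}}}
\def\CX{{\mathcal{X}}}
\def\BC{{\mathbf{C}}}
\def\BD{{\mathbf{D}}}
\def\BG{{\mathbf{G}}}
\def\BR{{\mathbf{R}}}
\def\BZ{{\mathbf{Z}}}
\def\bi{{\mathbf{i}}}
\def\bj{{\mathbf{j}}}
\def\one{{\mathbf{1}}}
\def\w{{\mathsf{w}}}
\def\eps{\varepsilon}
\def\iso{\buildrel \sim\over\to}

\begin{document}
\title{Abelian $2$-Representations from Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Kac-Moody algebras act on categories of coherent sheaves. Cautis, Kamnitzer
and Licata \cite{CauKaLi} found such an action on the derived categories of
Nakajima's quiver varieties, and Rouquier \cite{Rou3} obtained the simple
$2$-representations of $\Gsl_2$ from matrix factorizations on spaces of
quasi-maps. These categories are triangulated. Much of the theory of
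$2$-representations (crystals, perverse equivalences, positivity) needs an
abelian category and exact functors, as provided by cyclotomic quiver Hecke
algebras. We prove that these coherent $2$-representations are derived
categories of abelian ones, in every symmetrizable type.

\smallskip
Starting from a symmetrizable Cartan matrix, quiver Hecke parameters and a
dominant weight $\lambda$, we consider smooth varieties $\CX_\beta$ with a
potential. For $\Gsl_2$, the spaces of quasi-maps are of this form. We show
that graded matrix factorizations on $\CX_\beta$ form the bounded derived
category of a finite-dimensional graded Frobenius algebra $\Lambda_\beta$
(Theorem \ref{th:algebra}). The Hecke functors are exact on
$\Lambda_\beta$-modules and define a $2$-representation, and the cyclotomic
quiver Hecke algebra is the endomorphism ring of a projective
$\Lambda_\beta$-module (Theorem \ref{th:2rep}). In particular, for every
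Nakajima variety $\CM(\beta,\lambda)$ of a quiver without loops, we obtain an
equivalence
$$D^b\bigl(\Coh^{\BG_m}\CM(\beta,\lambda)\bigr)\simeq
D^b(\Lambda_\beta\mModgr).$$
The simple modules give a basis of the whole equivariant $K$-theory, not only
of the submodule generated by the highest weight vector, in which the
Chevalley generators act with non-negative coefficients.

\smallskip
The construction goes through an affinization of the quiver Hecke category.
For symmetric Cartan matrices, Rouquier and Shan, Varagnolo and Vasserot
\cite{Rou3,ShaVarVas,VarVas1} proposed to look for it among coherent sheaves
on cotangent stacks, and \cite{Rou3} asks for a theory covering the
symmetrizable case. We use modules over Clifford algebras, a Koszul dual model
that makes sense in that generality. Its product is exact for a perverse
$t$-structure (Proposition \ref{pr:perverse}), and it contains the quiver
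Hecke category as a full monoidal subcategory (Theorem \ref{th:Hecke}).

\smallskip
In the symmetric case, a $t$-structure with an exact Hall product is due to
Cautis \cite{Cau}. It builds on the Koszul-perverse sheaves of Cautis and
Williams \cite{CauWi}, who also announce a description by Clifford algebras,
and on Bezrukavnikov's work on the nilpotent cone \cite{Be}. Potentials of our
kind appear for non-symmetric types in \cite{VarVas2}. We cut out quiver
varieties by the windows of \v{S}penko--Van den Bergh and Halpern-Leistner--Sam
\cite{SpVdB,HLS}, and the projection to a window follows the method of
P\u{a}durariu \cite{Pa}. The main new point is that taking an extreme weight
is $t$-exact, so that windows inherit the perverse $t$-structure. The triangle
defining our functors is modelled on an exact sequence of Kang and Kashiwara
\cite{KaKa}.

Other $t$-structures on symplectic resolutions come from quantization in
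characteristic $p$ \cite{Kal,BeMi}, and from actions of quantum affine
algebras on certain varieties of type $A$ \cite{CauKo}. We expect
$\Lambda_\beta$ to be Koszul dual to one of the non-commutative resolutions of
\cite{Kal}, but we do not prove that its grading is positive. Nor do we give
the presentation of the affinized monoidal category by generators and
relations asked for in \cite{Rou3}.

\section{Clifford modules}
\subsection{Quivers}
\label{se:quivers}
We work over $\BC$. Fix a finite set $I$, positive integers $(d_i)_{i\in I}$,
and a finite quiver with vertex set $I\sqcup\{\infty\}$, with no loops and no
arrow starting at $\infty$. For each arrow $h:i\to j$, fix a polynomial
$Q_h(u,v)$, homogeneous of degree $2b_h>0$ for $\deg u=2d_i$ and
$\deg v=2d_j$. When $j\in I$, we assume that $Q_h(u,0)$ and $Q_h(0,v)$ are
non-zero. When $j=\infty$, we assume that $Q_h=u^{m_h}$ for some $m_h\ge 1$.

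For $i\neq j$ in $I$, put
$$P_{ij}=\prod_{h:i\to j}Q_h,\qquad Q_{ij}(u,v)=P_{ij}(u,v)P_{ji}(v,u),\qquad
a_{ij}=-\deg_uQ_{ij}.$$
With $a_{ii}=2$, this is a Cartan matrix symmetrized by $(d_i)$. Let $\Gk$ be
its Kac-Moody algebra, and let $H(\beta)$ be the quiver Hecke algebra with
parameters $Q_{ij}$ \cite[\S 3.2]{Rou1}. Let $\lambda$ be a dominant weight
with $\langle\lambda,\alpha_i^\vee\rangle=\sum_{h:i\to\infty}m_h$.

All symmetrizable Cartan matrices and all dominant weights occur. So do all the
usual parameters, normalized by $Q_{ij}=1$ when $a_{ij}=0$: take one arrow for
each pair with $a_{ij}\neq 0$. The \emph{Nakajima case} is the one where
$d_i=1$, $Q_h=u-v$ for arrows within $I$, and $m_h=1$.

\subsection{Clifford algebras}
Let $\Sigma$ be a finite set coloured by $I\sqcup\{\infty\}$, with at most one
element of colour $\infty$, also denoted by $\infty$. An arrow $a\to b$ of
$\Sigma$ is a pair of elements together with an arrow $h$ from the colour of
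$a$ to the colour of $b$. For $B\subset\Sigma$, let $o(B)$ be the number of
arrows from $B$ to its complement $B^c$. For $\nu\in\BR^\Sigma$, put
$\nu(B)=\sum_{a\in B}\nu_a$.

Let $V=\bigoplus V_i$ be the vector space with basis $\Sigma$, and let
$G=\prod_{i\in I\sqcup\{\infty\}}\GL(V_i)$, with diagonal torus $T$ and Weyl
group $W$. Put
$$\Gg=\bigoplus_{i\in I}\End(V_i),\quad
N^+=\bigoplus_{h:i\to j}\Hom(V_i,V_j),\quad
N^-=\bigoplus_{h:i\to j}\Hom(V_j,V_i),$$
and $N=N^+\oplus N^-$. Let $\Gt\subset\Gg$ be the diagonal matrices and
$\CN\subset\Gg$ the nilpotent cone. The potential is the function
$$\w(x,a,a')=\sum_h\tr\bigl(a'_h\cdot Q_h(x)a_h\bigr)$$
on $\Gg\times N^+\times N^-$, where $u^rv^s$ acts on $\Hom(V_i,V_j)$ by
$a\mapsto x_j^sax_i^r$. Let $A$ be the Clifford algebra over $\CO(\Gg)$
generated by $N$, with relations $n^2=\w(x,n)$ for $n\in N$.

Gradings are by $\BZ\times\BZ/2$, with the usual sign rule, and $q$, $\pi$
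denote the two shifts. We put $q_i=q^{d_i}$. Linear functions on $\End(V_i)$
are even of degree $2d_i$, and the summands of $N$ indexed by $h$ are odd of
degree $b_h$. Let $\CD(\Sigma)$ be the bounded derived category of finitely
generated graded $G$-equivariant $A$-modules, and $\CD^\nil(\Sigma)$ the
subcategory of complexes with cohomology supported on $\CN$. The notations
$\Hom$, $\Ext$ and $R\Hom$ include all shifts of the grading. Restrictions to
subvarieties of $\Gg$ are derived.

The \emph{weights} of $X\in\CD(\Sigma)$ are the weights of $T$ on the
cohomology of $X|_0$, that is, on the generators of a minimal free resolution
over $\CO(\Gg)$. We write $\deg_BX$ for the maximum of $\nu(B)$ over these
weights $\nu$. The character of $X|_0$ is a $W$-invariant Laurent polynomial
$\ch X$ in variables $(z_a)_{a\in\Sigma}$, with coefficients in
$\BZ[q^{\pm1},\pi]/(\pi^2-1)$.

We often use Nakayama's lemma in the following form: if an endomorphism $c$ of
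a complex $C$ has positive degree, and $H^m(C)$ is non-zero with degrees
bounded below, then the cone of $c$ has non-zero $H^m$.

\subsection{Convolution}
Let $B\subset\Sigma$. Let $P\subset G$, $\Gp\subset\Gg$ and $N_\Gp\subset N$
consist of the elements preserving the span of $B$. We have block decompositions
$\Gp=\Gl\oplus\Gu$ and $N_\Gp=N_\Gl\oplus N_\Gu$, and a Levi subgroup $L$. The
Clifford algebra $A_\Gl$ of $N_\Gl$ over $\CO(\Gl)$ is the tensor product of
the algebras attached to $B$ and $B^c$. Let $\CD(B,B^c)$ be the corresponding
derived category. It is the category attached to two disjoint copies of the
quiver, so all our results apply to it.

The trace of a block triangular matrix only depends on its diagonal blocks.
So the Clifford algebra of $N_\Gp$ over $\CO(\Gp)$ is
$$A_\Gp=\CO(\Gu)\otimes A_\Gl\otimes\Lambda(N_\Gu).$$
The algebra $A|_\Gp$ is free over $A_\Gp$. It has a $P$-stable filtration with
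associated graded $\Lambda(N/N_\Gp)\otimes A_\Gp$. Let $\delta_B$ be the line
$\det(N^+/N^+\cap N_\Gp)^{-1}$, with its natural parity, placed in degree $0$.
Its character is the product of $\pi z_a/z_b$ over the arrows $a\to b$ from $B$
to $B^c$. For $Y\in\CD(B,B^c)$, put
$$\Ind_BY=R\Ind_P^G\Bigl(A|_\Gp\otimes_{A_\Gp}
\bigl(\CO(\Gu)\otimes Y\otimes\delta_B\bigr)\Bigr),$$
where $N_\Gu$ acts by $0$ on $\CO(\Gu)\otimes Y$. This is an object of
$\CD(\Sigma)$, because $G\times^P\Gp\to\Gg$ is proper.

We put $X*X'=\Ind_B(X\boxtimes X')$. By transitivity of induction, the tensor
identity and multiplicativity of determinants, every bracketing of an iterated
product is canonically isomorphic to the functor given by the same formula for
a partial flag. So the categories $\CD(\Sigma)$ with $\infty\notin\Sigma$ form
a monoidal category, which acts on both sides on those with $\infty\in\Sigma$.
When $\Sigma$ is a single element of colour $i\in I$, we have $A=\BC[x]$. We
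denote by $\CF_{i,m}$ the free module with generator of weight $m$, and we put
$\CF_i=\CF_{i,0}$.

\subsection{Characters}
For $a\neq b$ in $\Sigma$, put $\zeta(a,b)=(1-q_i^2z_a/z_b)/(1-z_a/z_b)$ if $a$
and $b$ have the same colour $i$, and otherwise
$$\zeta(a,b)=\prod_{h:a\to b}(q^{b_h}+\pi z_a/z_b)
\prod_{h:b\to a}(1+\pi q^{b_h}z_b/z_a).$$
The Koszul resolution of $\Gp\subset\Gg$ and Weyl's character formula give
\begin{equation}
\label{eq:shuffle}
\ch\Ind_BY=\sum_{w\in W/W_L}w\Bigl(\ch Y\cdot
\prod_{a\in B,\ b\notin B}\zeta(a,b)\Bigr).
\end{equation}
Suppose there is one arrow for each pair with $a_{ij}\neq0$, and set $\pi=-1$.
For colours $i,j\in I$ and $t=z_a/z_b$, we then have
$\zeta(a,b)/\zeta(b,a)=(1-q_i^{a_{ij}}t)/(q_i^{a_{ij}}-t)$. So the
characters of the $\CF_{i,m}$ satisfy the quadratic relations of Drinfeld's
affinization of $\Gk$.

\begin{lemma}
\label{le:injective}
The map $\ch$ is injective on $K_0(\CD^\nil(\Sigma))$.
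\end{lemma}

\begin{proof}
Let $\xi$ be a class of modules supported on a closed union of orbits
$Y\subset\CN$, with $\ch\xi=0$. Let $x$ be a point of an orbit that is open in
$Y$, and $K$ its stabilizer in $G\times\BG_m\times\mu_2$, where the last two
factors give the grading. By localization and d\'evissage, $\xi$ has an image
in the Grothendieck group of $K$-equivariant $A|_x$-modules, and if this image
vanishes then $\xi$ comes from the complement of the orbit. By induction on
$Y$, it is enough to show that the image vanishes.

The radical of the form $\w(x,-)$ generates a nilpotent ideal of $A|_x$. The
quotient is $\End(S)$, where $S$ is the exterior algebra of the image of $N^-$
modulo that radical. So the image of $\xi$ is $\chi[S]$ for some $\chi$ in the
representation ring $R(K)$. The restriction of $\ch\xi$ to $K$ is
$\chi[S]\lambda_{-1}(C)$, where $C$ is the conormal space of the orbit at $x$.

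A Levi subgroup of $K$ is a product of general linear groups, of $\mu_2$, and
of a Jacobson-Morozov $\BG_m$. So $R(K)$ embeds in the product of two domains,
given by $\pi=\pm1$. The class $[S]$ is non-zero in both, because arrows join
distinct vertices and hence give non-trivial weights. So is $\lambda_{-1}(C)$,
because $\BG_m$ has positive weights on $C$. We deduce that $\chi=0$.
\end{proof}

\subsection{Perverse modules}
Consider first complexes of graded equivariant $\CO(\Gg)$-modules supported on
$\CN$. Let $p(x)$ be the dimension of the Springer fibre of $x\in\CN$, which is
half the codimension of its orbit in $\CN$. Let ${}^pD^{\le0}$ consist of the
complexes $X$ with $H^m(X)_x=0$ for $m>p(x)$, and let ${}^pD^{\ge0}$ be its
image under $\BD=R\mathcal{H}om(-,\CO_\Gg)[\dim\Gt]$. By \cite[\S\S 3--4]{ArBe},
this defines a bounded $t$-structure with a heart of finite length on each
infinitesimal neighbourhood of $\CN$. Direct images between these
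neighbourhoods are $t$-exact and preserve the simple objects, which are
minimal extensions from reduced orbits. So we get such a $t$-structure on their
union. Tensoring with a finite-dimensional representation of $G$ is $t$-exact.

\begin{prop}
\label{pr:perverse}
There is a bounded $t$-structure on $\CD^\nil(\Sigma)$ for which the forgetful
functor to $\CO(\Gg)$-modules is $t$-exact. The objects of its heart, called
perverse, have finite length. The functors $\Ind_B$ and $*$ are $t$-exact.
\end{prop}

\begin{proof}
Consider the unbounded derived categories of all graded equivariant modules
over $\CO(\Gg)$ and over $A$. By \cite[Proposition 3.2]{AJS}, the objects of
${}^pD^{\le0}$, respectively of $A\otimes{}^pD^{\le0}$, generate a
$t$-structure. The first one extends the perverse $t$-structure. The forgetful
functor is left $t$-exact by adjunction, and right $t$-exact because
$A\simeq\Lambda(N)\otimes\CO(\Gg)$ as an equivariant module. It follows that
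truncations preserve $\CD^\nil(\Sigma)$. Lengths are finite because the
forgetful functor is exact and conservative.

As a complex of $\CO(\Gg)$-modules, $\Ind_BY$ is an iterated extension of
objects $\rho_*\sigma^*(Y\otimes E)$. Here $E$ is a representation of $L$, the
functor $\sigma^*$ is pullback along $\Gp\to\Gl$, and
$\rho:G\times^P\Gp\to\Gg$. The map $\rho$ is proper, between smooth varieties
of the same dimension with trivial canonical bundles. So $\rho_*\sigma^*$
commutes with $\BD$ up to a shift of grading, and it is enough to show that it
preserves ${}^pD^{\le0}$.

Let $Y\in{}^pD^{\le0}$ and $x\in\CN$. Let $Z_m\subset\rho^{-1}(x)$ be the
intersection with the support of $\sigma^*H^m(Y)$. The Springer fibre of $x$
maps onto $\rho^{-1}(x)$, and the fibres are Springer fibres for $L$. Over
$Z_m$ they have dimension at least $m$. So $\dim Z_m\le p(x)-m$, and
$R^r\rho_*\sigma^*H^m(Y)$ vanishes at $x$ when $r+m>p(x)$. Finally, exterior
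products are $t$-exact, since $p$ is additive and $\BD$ commutes with them.
\end{proof}

\section{Windows}
\subsection{Extreme weights}
Fix $B\subset\Sigma$ and $y\in\BZ$. We say that $Y\in\CD(B,B^c)$ has
\emph{level} $y$ if all its weights satisfy $\nu(B)=y$. Let $\gamma$ be the
central cocharacter of $L$ with $\langle\gamma,\nu\rangle=\nu(B)$. For
$Z\in\CD(\Sigma)$ with $\deg_BZ\le y+o(B)$, put
$$\Res_B^yZ=q^{-c}\,\delta_B^{-1}\otimes(Z|_\Gl)_{y+o(B)}.$$
The subscript denotes a weight space for $\gamma$, and $q^c$ is the product of
the $q_i^2$ over the pairs $a\in B$, $b\notin B$ of the same colour $i$. This
is an object of level $y$. It is zero if and only if $\deg_BZ<y+o(B)$.

\begin{lemma}
\label{le:adjoint}
For $Y$ of level $y$ and $Z$ as above, there are functorial isomorphisms
\begin{align*}
R\Hom(\Ind_BY,Z)&\simeq R\Hom(Y,\Res_B^yZ),\\
R\Hom(Z,\Ind_{B^c}Y)&\simeq R\Hom(\Res^y_BZ,Y),
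\end{align*}
the second one up to a shift of grading that does not depend on $Y$ and $Z$.
\end{lemma}

\begin{proof}
Let $M$ and $M'$ be bounded complexes of finitely generated $P$-equivariant
$A_\Gp$-modules. Assume that the $\gamma$-weights of $M|_\Gl$ are $\ge m$ and
those of $M'|_\Gl$ are $\le m$. We claim that
\begin{equation}
\label{eq:extreme}
R\Hom_{A_\Gp,P}(M,M')\simeq
R\Hom_{A_\Gl,L}\bigl((M|_\Gl)_m,(M'|_\Gl)_m\bigr).
\end{equation}
The spaces $\Gu$ and $N_\Gu$ have weight $1$, and the generators of $\CO(\Gu)$
have weight $-1$. Over $\CO(\Gu)\otimes A_\Gl$, the complex $M$ is an iterated
extension of the $\CO(\Gu)\otimes(M|_\Gl)_k$, and similarly for $M'$. So $M'$
has cohomology in weights $\le m$, and its part of weight $m$ is
$(M'|_\Gl)_m$. The Chevalley-Eilenberg resolution for $\Gu$ and the Koszul
resolution for $\Lambda(N_\Gu)$ filter the left side of (\ref{eq:extreme}) by
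shifts of
$$R\Hom_{A_\Gl,L}\bigl(\Lambda^r\Gu\otimes S^sN_\Gu\otimes(M|_\Gl)_k,M'\bigr).$$
Only the term with $r=s=0$ and $k=m$ survives. This proves the claim.

The right adjoint of $R\Ind_P^G$ is $-\otimes\omega_{G/P}[\dim G/P]$. The right
adjoint of the direct image along $\Gp\subset\Gg$ is restriction tensored with
$\det(\Gg/\Gp)[-\dim G/P]$. These two twists cancel, up to $q^{-c}$. Hence
$$R\Hom(\Ind_BY,Z)\simeq
R\Hom_{A_\Gp,P}\bigl(\CO(\Gu)\otimes Y\otimes\delta_B,\,q^{-c}Z|_\Gp\bigr),$$
and (\ref{eq:extreme}) gives the first isomorphism.

Let $\Gp'$ be the parabolic attached to $B^c$. The projection of $A|_{\Gp'}$
onto the top piece of its filtration is a Frobenius form over $A_{\Gp'}$. So
inducing a module from $A_{\Gp'}$ is the same as coinducing its twist by
$\det(N/N_{\Gp'})$. Up to grading, we have
$\delta_{B^c}\otimes\det(N/N_{\Gp'})=\delta_B$. Therefore
$R\Hom(Z,\Ind_{B^c}Y)$ is the space of derived morphisms over $A_{\Gp'}$ from
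$Z|_{\Gp'}$ to the pullback of $Y\otimes\delta_B$. We conclude by
(\ref{eq:extreme}) for $\Gp'$ and $-\gamma$.
\end{proof}

\begin{lemma}
\label{le:Serre}
If $Z$ is perverse and $\deg_BZ\le y+o(B)$, then $\Res_B^yZ$ is perverse.

For $Z\in\CD^\nil(\Sigma)$, the number $\deg_BZ$ is the maximum of the
$\deg_BS$, where $S$ runs over the composition factors of the perverse
cohomology of $Z$. If $Z$ is perverse, it is also the total degree of $\ch Z$
in the variables $(z_a)_{a\in B}$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:adjoint} and the $t$-exactness of $\Ind_B$ and $\Ind_{B^c}$,
the object $\Res^y_BZ$ receives no map from ${}^pD^{<0}$ and has no map to
${}^pD^{>0}$. So it is perverse.

Let now $y+o(B)$ be the maximum of the $\deg_BS$. The functor $\Res_B^y$ is
$t$-exact on the triangulated category generated by the $S$, and it is non-zero
on one of them. So $\Res^y_BZ\neq0$, which gives the second statement. If $Z$
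is perverse, then $\Res_B^yZ$ is a non-zero perverse object. Its character is
non-zero by Lemma \ref{le:injective}, which gives the last statement.
\end{proof}

\subsection{Induced objects}
We now consider objects of total weight zero, that is, with $\nu(\Sigma)=0$ for
all weights $\nu$. Fix $\theta\in\BR^\Sigma$, constant on each colour, with
$\theta(\Sigma)=0$. For $C\subset\Sigma$, put
$$\eps_\nu(C)=\nu(C)-o(C)-\theta(C),\qquad \eps_X(C)=\deg_CX-o(C)-\theta(C).$$

\begin{lemma}
\label{le:induced}
Let $Y\in\CD(B,B^c)$ have level $y$, and put $Y'=Y\otimes\delta_B$ and
$M=y-\theta(B)$. Assume that $\eps_{Y'}(C)\le M$ for $C\subset B$, and that
$\eps_{Y'}(C)<M$ for $C\supsetneq B$. Let $Z$ be $\Ind_BY$ or $\Ind_{B^c}Y$.

Then $\eps_Z(C)\le M$ for all $C$, with equality only if $C$ is $W$-conjugate
to a subset of $B$. Moreover, the unit $Y\to\Res^y_B\Ind_BY$ and the counit
$\Res_B^y\Ind_{B^c}Y\to Y$ of Lemma \ref{le:adjoint} are isomorphisms.
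\end{lemma}

\begin{proof}
Tensoring with the Koszul complex on generators of $\CO(\Gg)^G$ commutes with
our functors, preserves the set of weights, and is conservative by Nakayama's
lemma. So we can assume that $Y$ has nilpotent support. The hypotheses bound
the degrees of $Y$ along subsets of $B$ and of $B^c$. By Lemma \ref{le:Serre},
they pass to composition factors, so we can assume that $Y$ is perverse. The
degrees of $Z$ can then be read from (\ref{eq:shuffle}).

Let $\nu$ be a weight of $Y'$, and rescale the variables in $C$ by a parameter
tending to infinity. Factors $\zeta$ for equal colours remain bounded. In both
$\zeta(a,b)$ and $\zeta(b,a)$, an arrow $a\to b$ contributes a polynomial of
degree one in $z_a/z_b$. So the degree of $z^\nu\delta_B^{-1}\prod\zeta$ is at
most $\nu(C)+e$, where $e$ is the number of arrows between $C\setminus B$ and
$B\setminus C$, in either direction. Counting arrows gives
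$$o(C)+o(B)=o(C\cap B)+o(C\cup B)+e.$$
It follows that
$$\nu(C)+e-o(C)-\theta(C)=\eps_\nu(C\cap B)+\eps_\nu(C\cup B)-M\le M,$$
with equality only if $C\subset B$. Summing over $W/W_L$ proves the first
statement.

When $C=B$, only the trivial coset contributes to the top degree. So
$\ch\Res^y_BZ$ is a shift of $\ch Y$. By Lemma \ref{le:injective}, the perverse
objects $\Res_B^yZ$ and $Y$ have the same length. In particular, $Y\neq 0$
implies $Z\neq0$. Let $K$ be the kernel of the unit. The map
$\Ind_BK\to\Ind_BY$ is injective by exactness and zero by adjunction, so
$K=0$. Hence the unit is an isomorphism. Dually, the counit is surjective,
hence an isomorphism.
\end{proof}

\subsection{Projection}
Let $\CD^\theta(\Sigma)$ be the subcategory of objects $X\in\CD(\Sigma)$ of
total weight zero with $\eps_X(C)\le0$ for all $C$. The condition says that the
weights of $X$ lie in the zonotope
$$\Delta^\theta=\theta+\sum_{a\to b}[0,1]\cdot(e_a-e_b),$$
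where $(e_a)$ is the standard basis of $\BR^\Sigma$. We say that $\theta$ is
\emph{generic} if $\theta(C)\notin\BZ$ for $\emptyset\neq C\neq\Sigma$.

\begin{prop}
\label{pr:window}
The inclusion of $\CD^\theta(\Sigma)$ in $\CD(\Sigma)$ has a left adjoint $\pr$.
If $\infty\in\Sigma$ and $\theta$ is generic, then
$\CD^\theta(\Sigma)\subset\CD^\nil(\Sigma)$. In that case, the perverse
$t$-structure restricts to $\CD^\theta(\Sigma)$, and its heart
$\CC^\theta(\Sigma)$ is a Serre subcategory of the category of perverse
modules.
\end{prop}

\begin{proof}
The total weight splits $\CD(\Sigma)$ into a direct sum. Let $Z$ have total
weight zero, and assume that $M=\max_C\eps_Z(C)$ is positive. Choose $B$ of
maximal size with $\eps_Z(B)=M$, and put $y=M+\theta(B)$ and $Y=\Res^y_BZ$.
Then $Y$ satisfies the hypotheses of Lemma \ref{le:induced}. By Lemma
\ref{le:adjoint}, $\Ind_BY$ is left orthogonal to $\CD^\theta(\Sigma)$.

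Let $Z'$ be the cone of $\Ind_BY\to Z$. We have $\eps_{Z'}\le M$ and
$\Res^y_BZ'=0$. So the conjugates of $B$ no longer reach the value $M$, and any
new subset that reaches it is smaller than $B$. After finitely many steps, $M$
decreases. Since it lies in a discrete set, we eventually arrive in
$\CD^\theta(\Sigma)$. This constructs $\pr$.

Let now $\theta$ be generic, $\infty\in\Sigma$ and $Z\in\CD^\theta(\Sigma)$.
Suppose the support of $Z$ is not contained in $\CN$. Being closed and
$G$-stable, it contains a non-zero $x\in\Gt$. Let $B$ be the set of
$a\neq\infty$ with $x_a\neq0$, and put $e=o(B)+o(B^c)$. The $\gamma$-weights of
$Z|_x$ lie in an interval of length $e$ with non-integral endpoints, so they
differ by less than $e$. On the other hand, the conditions on the $Q_h$ show
that $\w(x,-)$ is a perfect pairing between the parts of $N$ of weights $1$ and
$-1$, which have dimension $e$. These parts generate the algebra
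$\End(\Lambda\BC^e)$, and every non-zero graded module over it has two weights
differing by $e$. This is a contradiction. The last statement follows from
Lemma \ref{le:Serre}.
\end{proof}

\subsection{Removing an element}
\label{se:E}
Take $\theta=0$, let $t\in\Sigma$ have colour $i\in I$, and let
$Z\in\CD^0(\Sigma)$ have nilpotent support. Let $E_iZ$ be the object
$\Res^0_{\{t\}}Z$, with the action of the variable $x_t$ forgotten. Since $x_t$
acts nilpotently on cohomology, it lies in $\CD^\nil(\Sigma\setminus t)$. The
functor $E_i$ is $t$-exact by Lemma \ref{le:Serre}, and we have
\begin{gather}
\label{eq:adjE}
R\Hom(\CF_i*Y,Z)\simeq R\Hom(Y,E_iZ)\quad\text{for }Y\in\CD(\Sigma\setminus t),\\
\label{eq:chE}
\ch E_iZ=\frac{q^{-c}}{1-q_i^2}\lim_{z_t\to\infty}\delta_{\{t\}}^{-1}\ch Z.
\end{gather}
A weight $\nu'$ of $E_iZ$ comes from a weight $\nu$ of $Z$ with
$\nu_t=o(\{t\})$. Computing the left side in $\Sigma\setminus t$, we find
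\begin{equation}
\label{eq:weightsE}
\nu'(C)-o(C)=\nu(C\cup t)-o(C\cup t).
\end{equation}
In particular, $E_iZ\in\CD^0(\Sigma\setminus t)$.

\section{Quiver Hecke algebras}
For a word $\bi=(i_1,\ldots,i_n)$ in $I$, put
$\CF_\bi=\CF_{i_1}*\cdots*\CF_{i_n}$. The endomorphisms $x$ of the factors give
endomorphisms $x_1,\ldots,x_n$ of $\CF_\bi$. We define
$\tau:\CF_i*\CF_j\to\CF_j*\CF_i$ as follows.

\smallskip
$\bullet$ If $i=j$, then $\CF_i*\CF_i$ is the direct image of the structure
sheaf of the Grothendieck-Springer resolution of $\mathfrak{gl}_2$. So it is
$\CO(\Gg)\otimes_{\CO(\Gg)^G}\BC[x_1,x_2]$. We let $\tau$ be the Demazure
operator $(x_1-x_2)^{-1}(s-1)$, where $s$ exchanges the variables.

\smallskip
$\bullet$ If $i\neq j$, then $A$ is a tensor product of algebras $A_h$, indexed
by the arrows between $i$ and $j$. The algebra $A_h$ has generators $r\in N^+$
and $r'\in N^-$, with $rr'+r'r=Q_h$. The module $\CF_i*\CF_j$ is the tensor
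product of the modules $M^+_h=A_h/A_hr$ for $h:j\to i$ and
$M_h^-=(A_h/A_hr')\otimes r^{-1}$ for $h:i\to j$. The elements killed by $r$
form a free module of rank one, with generator $\eta=1$ in $M_h^+$ and
$\eta=r\otimes r^{-1}$ in $M_h^-$. There are even morphisms of degree $b_h$
$$M_h^+\to M_h^-,\ \eta\mapsto\eta\qquad\text{and}\qquad
M_h^-\to M_h^+,\ \eta\mapsto Q_h\eta.$$
We let $\tau$ be their tensor product.

\begin{thm}
\label{th:Hecke}
The morphisms $x$ and $\tau$ induce an isomorphism of graded algebras
$H(\beta)\iso\End(\bigoplus_\bi\CF_\bi)$, where $\bi$ runs over the words of
weight $\beta$. We have $\Ext^m(\CF_\bi,\CF_\bj)=0$ for $m\neq0$.
\end{thm}

\begin{proof}
Let $\CL_\bj$ be the product of the modules $\CF_{j_a}/x$. It is the tensor
product of $\CF_\bj$ with the Koszul complex on $x_1,\ldots,x_n$. It is
perverse, and it lies in $\CD^0(\Sigma)$ by (\ref{eq:shuffle}) and Lemma
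\ref{le:Serre}. By \S\ref{se:E}, the complex
$R\Hom(\CF_\bi,\CL_\bj)=E_{i_n}\cdots E_{i_1}\CL_\bj$ is concentrated in degree
$0$. Each $\Ext^m(\CF_\bi,\CF_\bj)$ is finitely generated over $\CO(\Gg)^G$,
which acts by symmetric polynomials in the $x_a$. By Nakayama's lemma, it
vanishes for $m\neq0$ and is free over $\BC[x_1,\ldots,x_n]$ for $m=0$.

The graded rank is computed from (\ref{eq:chE}) and (\ref{eq:shuffle}), by
letting $z_1,\ldots,z_n$ tend to infinity in turn. The terms are indexed by the
permutations taking $\bi$ to $\bj$. An inverted pair of colours $i$, $j$
contributes $q_i^{-a_{ij}}$, and any other pair contributes $1$. This is the
graded rank of $1_\bj H(\beta)1_\bi$ \cite[Theorem 3.7]{Rou1}. So it is enough
to show that $x$ and $\tau$ define an injective morphism from $H(\beta)$.

By freeness, this can be checked over the open set of $\Gg$ where the
eigenvalues of each colour are distinct and no $Q_h$ vanishes on them. Let
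$\Gt^\circ$ be its intersection with $\Gt$. Over $\Gt^\circ$, the object
$\CF_\bi$ is a direct sum of spinor modules, indexed by the orderings of
$\Sigma$ with colour sequence $\bi$. In each summand, the elements killed by
$N^+$ form a line. It has the generator
$$\eta=r_1\cdots r_k\otimes(r_1\wedge\cdots\wedge r_k)^{-1},$$
where $r_1,\ldots,r_k$ is a basis of $N^+$ modulo the maps preserving the flag.
These generators are even, they are permuted by the normalizer of $T$, and they
are multiplicative under the associativity isomorphisms.

It follows that the sections of $\CF_\bi$ over $\Gt^\circ$ that are killed by
$N^+$ and fixed by the normalizer of $T$ form a localization of
$\BC[x_1,\ldots,x_n]$. They generate $\CF_\bi|_{\Gt^\circ}$, so they detect
morphisms. On them, $\tau$ in position $a$ acts by the Demazure operator if
$i_a=i_{a+1}$, and by $P_{i_ai_{a+1}}(x_{a+1},x_a)s_a$ otherwise. These are
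the operators of the faithful polynomial representation of $H(\beta)$
\cite[Proposition 3.12]{Rou1}.
\end{proof}

\section{Finite-dimensional algebras}
Let $\beta=\sum_in_i\alpha_i$, and let $\Sigma_\beta$ consist of $\infty$ and of
$n_i$ elements of each colour $i$. Let
$\bar G=\prod_{i\in I}\GL(V_i)$, which we identify with the quotient of $G$ by
the scalars. Objects of total weight zero are the $\bar G$-equivariant ones.

A point of $\Gg\times N$ is \emph{stable} if $V_\infty$ generates $V$ under the
maps $x_i$, $a_h$ and $a'_h$. The group $\bar G$ acts freely on stable points.
The quotient $\CX_\beta$ is smooth of dimension $\dim N$, and projective over
$\Spec\CO(\Gg\times N)^G$.

The torus $\BG_m^2$ acts on $\Gg\times N$. The first factor gives the degree,
linear functions on the summands of $N$ having degree $-b_h$. The second factor
scales $N$ and fixes $\Gg$. So $\w$ has weight $(0,2)$. Let $\MF(\CX_\beta,\w)$
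be the derived category of $\BG_m^2$-equivariant coherent factorizations.

\begin{thm}
\label{th:algebra}
Let $\theta$ be generic. There are a finite-dimensional graded Frobenius
algebra $\Lambda_\beta^\theta$ and equivalences
$$\MF(\CX_\beta,\w)\simeq\CD^\theta(\Sigma_\beta)\simeq
D^b(\Lambda^\theta_\beta\mModgr),$$
where the second one identifies $\CC^\theta(\Sigma_\beta)$ with the category of
finite-dimensional graded modules.

In the Nakajima case, $\Lambda_\beta^\theta$ can be chosen with parity equal to
the degree modulo $2$. Its category of $\BZ$-graded modules is then derived
equivalent to $\Coh^{\BG_m}\CM(\beta,\lambda)$, where $\BG_m$ scales all arrows
with weight one.
\end{thm}

The proof occupies the rest of this section.

\subsection{Factorizations}
\label{se:MF}
For $X\in\CD(\Sigma_\beta)$ of total weight zero, let
$\Phi(X)=X\otimes S(N^*)$. Its differential is the sum of that of $X$ and of
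the canonical element of $N\otimes N^*$, and has square $\w$. The second
$\BG_m$ records the cohomological degree, with $N^*$ in degree $1$. The
$\BZ/2$-grading of the factorization is the sum of that degree and of the
parity.

The functor $\Phi$ is an equivalence onto the category of
$\bar G\times\BG_m^2$-equivariant factorizations on $\Gg\times N$. This is the
Koszul duality between a family of quadrics and its Clifford algebra
\cite{BDFIK}. Indeed, if $X$ and $X'$ are free over $\CO(\Gg)$, then the
complex $\Hom_{\CO(\Gg)}(X,X')\otimes S(N^*)$ of morphisms from $\Phi X$ to
$\Phi X'$ computes $R\Hom_A(X,X')$, by the Koszul resolution of the bimodule
$A$. The right adjoint $R\Hom(\Phi A,-)$ is a twist of the restriction to
$N=0$, and it is conservative by Nakayama's lemma.

The fibre of $\Phi(X)$ at the origin is $X|_0$. Taking minimal models, we see
that $\Phi$ identifies $\CD^\theta(\Sigma_\beta)$ with the category of
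factorizations by bundles $E\otimes\CO$, where $E$ is a representation with
weights in $\Delta^\theta$.

We now apply \cite[Theorem 3.2 and \S 5]{HLS}. Given a self-dual representation
of a reductive group, let $\nabla$ be the polytope defined by
$|\langle\gamma,\nu\rangle|\le\eta_\gamma/2$ for all cocharacters $\gamma$.
Here $\eta_\gamma$ is the sum of the positive $\gamma$-weights of the
representation, minus the same sum for the Lie algebra. Consider a translate of
$\nabla$ by a $W$-invariant vector, with no weight on its boundary, and a
stability character that is not parallel to a facet. The result is that
bundles with weights in that translate generate a subcategory whose
restriction to the stable quotient is an equivalence. The same holds for
equivariant factorizations of an invariant potential.

For $\Gg\times N$, the contributions of $\Gg$ to $\eta_\gamma$ cancel, and
$\Delta^\theta$ is a $W$-invariant translate of $\nabla$. Its facets are of the
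form $\eps_\nu(C)=0$. They contain no weight, because $\theta$ is generic, and
they are not parallel to the determinant character. We have assumed here that
the arrows connect $\Sigma_\beta$. If they do not, there is no stable point and
no weight in $\Delta^\theta$. In both cases, we obtain
$\CD^\theta(\Sigma_\beta)\iso\MF(\CX_\beta,\w)$.

\smallskip
The canonical bundle of $\CX_\beta$ is trivial, with a generator of
cohomological degree $\dim N=\dim\CX_\beta$. So the dualizing complex
$\omega[\dim\CX_\beta]$ is $\CO$ up to a shift of grading. Grothendieck duality
over $\Spec\CO(\Gg\times N)^G$ now shows that, up to such a shift,
\begin{equation}
\label{eq:CY}
R\Hom(X,X')\simeq R\Hom(X',X)^*
\end{equation}
for $X,X'\in\CD^\theta(\Sigma_\beta)$, whenever $R\Hom(X',X)$ has finite total
dimension.

\subsection{Projective objects}
Let $\CP$ be the category of perverse $\CO(\Gg)$-modules with weights in
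$\Delta^\theta$. The results above apply to $\CO(\Gg)$-modules, by taking the
quiver with no arrows. In particular, $\CP$ is a Serre subcategory.

\begin{lemma}
\label{le:silting}
There is a perfect complex $K$ of graded equivariant $\CO(\Gg)$-modules such
that $R\Hom(K,X)$ is non-zero and concentrated in degree $0$ for every non-zero
$X\in\CP$.
\end{lemma}

\begin{proof}
We work with the quiver with no arrows. Order $\Sigma_\beta$, and order weights
lexicographically. The largest weight of an object is dominant. Let $\mu$ be a
dominant weight in $\Delta^\theta$. Let $\CP_{\le\mu}$ and $\CP_{<\mu}$ consist
of the objects of $\CP$ whose weights satisfy the indicated bound.

Let $\CF_\mu$ be the ordered product of the free modules of rank one and
weights $\mu_a$, and let $\CF^{(r)}_\mu$ be the product of their quotients by
$x^r$. By (\ref{eq:shuffle}), the weights of $\CF^{(r)}_\mu$ satisfy
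$\nu(C)\le\max_{w\in W}\mu(wC)$, so $\CF^{(r)}_\mu\in\CP_{\le\mu}$. We note three
facts.

(a) For every perverse $X$, the complex $R\Hom(\CF_\mu,X)$ is in degrees $\ge0$.
Indeed, it has finite-dimensional cohomology, so it has the same lowest degree
as its Koszul cohomology $R\Hom(\CF_\mu^{(1)},X)$.

(b) On $\CP_{\le\mu}$, the functor $R\Hom(\CF_\mu,-)$ takes values in degree
$0$, and its kernel is $\CP_{<\mu}$. This follows by applying Lemmas
\ref{le:adjoint} and \ref{le:Serre} to the elements of $\Sigma_\beta$ in turn.
As in Lemma \ref{le:Serre}, it implies that both are Serre subcategories.

(c) Every $X\in\CP_{\le\mu}$ receives a map from a finite sum of shifts of
$\CF_\mu^{(r)}$, for some $r$, with cokernel in $\CP_{<\mu}$. Indeed, by (b),
$\Hom(\CF_\mu^{(r)},X)=\Hom(\CF_\mu,X)$ as soon as the $x_a^r$ kill the right
side.

We construct by induction on $\mu$ a complex $K$ with the required property on
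$\CP_{\le\mu}$, such that in addition $R\Hom(K,X)$ is in degrees $\ge0$ for
every perverse $X$. Let $K$ be such a complex for $\CP_{<\mu}$. Since $K$ is
perfect, there is a bound on the degrees in which $\Ext^*(K,-)$ is non-zero on
$\CP_{\le\mu}$. Assume that the largest such degree $m$ is positive.

The functor $\Ext^m(K,-)$ is right exact on $\CP_{\le\mu}$ and vanishes on
$\CP_{<\mu}$. By Nakayama's lemma, $\Ext^{>m}(K,\CF_\mu)=0$. So
$\Ext^m(K,\CF_\mu)$ surjects onto each $\Ext^m(K,\CF^{(r)}_\mu)$. A finite set
of generators of $\Ext^m(K,\CF_\mu)$ over $\CO(\Gt)$ gives a map
$K\to\CF'[m]$, where $\CF'$ is a sum of shifts of $\CF_\mu$. By (c), the map
$\Hom(\CF',X)\to\Ext^m(K,X)$ is onto for all $X\in\CP_{\le\mu}$.

Replace $K$ by the fibre of $K\to\CF'[m]$. By (b), this lowers $m$ and does not
change $R\Hom(K,-)$ on $\CP_{<\mu}$. By (a), it preserves the lower bound.
After finitely many steps there is no positive degree left, and
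$K\oplus\CF_\mu$ has the required properties.
\end{proof}

Put $\Pi=\pr(A\otimes K)$. For a non-zero $X\in\CC^\theta(\Sigma_\beta)$, the
complex $R\Hom(\Pi,X)=R\Hom_{\CO(\Gg)}(K,X)$ is non-zero and concentrated in
degree $0$. It is finite-dimensional, since it is finitely generated over
$\CO(\Gg)^G$ and $X$ has nilpotent support. In particular,
$\Pi\in{}^pD^{\le0}$. By (\ref{eq:CY}), $R\Hom(X,\Pi)$ is also concentrated in
degree $0$, so $\Pi\in{}^pD^{\ge0}$.

Thus the shifts of $\Pi$ form a family of projective generators of
$\CC^\theta(\Sigma_\beta)$, and they have no higher extensions with that
category in $\CD^\theta(\Sigma_\beta)$. Put
$\Lambda_\beta^\theta=\End(\Pi)^{\mathrm{opp}}$. This algebra is
finite-dimensional, and it is Frobenius by (\ref{eq:CY}). The functor
$R\Hom(\Pi,-)$ is $t$-exact and is an equivalence on hearts. It preserves all
$\Ext$-groups, since on both sides they are computed by resolutions by shifts
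of $\Pi$. So it is an equivalence onto $D^b(\Lambda^\theta_\beta\mModgr)$.

\subsection{Nakajima varieties}
In the Nakajima case, $\w=\langle x,\mu(a,a')\rangle$, where $\mu$ is a moment
map. At a critical point of $\w$, the endomorphism $x$ commutes with the arrows
and kills the images of $V_\infty$. So at a stable critical point, $V_\infty$
generates $V$ under the arrows alone. We can therefore replace $\CX_\beta$ by
the open set $(\Gg\times N^{\mathrm{st}})/\bar G$, where $N^{\mathrm{st}}$ is
Nakajima's stable locus.

The element $(-1,-1)$ of $\BG_m^2$ acts trivially on this space, and it splits
the category into two blocks exchanged by $\pi$. One of them corresponds to the
$A$-modules whose parity is the degree modulo $2$, and we can choose $\Pi$ in
that block. The torus $\BG_m^2/(-1,-1)$ is the product of a $\BG_m$ scaling $N$
and fixing $\w$, and of a $\BG_m$ scaling $\Gg$ and $\w$ with weight one. For a
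potential that is linear on the fibres of a vector bundle and given by a
regular section of the dual bundle, the category of equivariant factorizations
is the derived category of the zero locus of the section \cite{Is,Hi}. Here the
zero locus is
$(\mu^{-1}(0)\cap N^{\mathrm{st}})/\bar G=\CM(\beta,\lambda)$. This completes
the proof of Theorem \ref{th:algebra}.

\section{$2$-Representations}
\subsection{The action}
We now take $\theta_a=\epsilon$ for all $a\neq\infty$, with $\epsilon>0$
sufficiently small. This is a generic choice. The window is defined by the
inequalities $\nu(C)\le o(C)$, which are required to be strict when
$\infty\in C\neq\Sigma$. We write $\CD_\beta$, $\CC_\beta$ and $\Lambda_\beta$
for the corresponding categories and algebra. The category $\CC_0$ is that of
graded vector spaces, and we denote its one-dimensional generator by $\one$.

By (\ref{eq:weightsE}), the functor $E_i$ sends $\CD_{\beta+\alpha_i}$ to
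$\CD_\beta$. By (\ref{eq:adjE}), it has the left adjoint
$$F_i=\pr(\CF_i*-):\CD_\beta\to\CD_{\beta+\alpha_i}.$$
Iterating (\ref{eq:adjE}), we find that $F_{i_1}\cdots F_{i_n}$ and
$\pr(\CF_\bi*-)$ have the same right adjoint, so they are isomorphic. By
Theorem \ref{th:Hecke}, the quiver Hecke algebras act on products of the $F_i$.

\begin{thm}
\label{th:2rep}
The functors $E_i$ and $F_i$ are $t$-exact. Together with $x$ and $\tau$, they
define an integrable $2$-representation of $\Gk$ on
$\bigoplus_\beta\Lambda_\beta\mModgr$, where $\Lambda_\beta\mModgr$ has weight
$\lambda-\beta$.

The sum of the objects $F_{i_1}\cdots F_{i_n}\one$, over the words of weight
$\beta$, is a projective $\Lambda_\beta$-module. Its endomorphism algebra is
the cyclotomic quotient $H^\lambda(\beta)$.
\end{thm}

The proof rests on the next two lemmas.

\begin{lemma}
\label{le:triangle}
Up to a shift of the grading of the first term, there is a functorial
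distinguished triangle
$$X*\CF_i\to\CF_i*X\to F_iX\to$$
for $X\in\CD_\beta$. Up to a shift of grading, $F_i$ is also right adjoint to
$E_i$.
\end{lemma}

\begin{proof}
Write $\Sigma_{\beta+\alpha_i}=B\sqcup\{t\}$ with $B=\Sigma_\beta$, and put
$Y=X\boxtimes\CF_i$. It has level $0$, and $-\theta(B)=\epsilon$. For
$C\subset B$, the number $\eps_{Y\otimes\delta_B}(C)$ equals $\eps_X(C)$ if
$\infty\notin C$, and $\eps_X(C)+\epsilon$ otherwise. So Lemma
\ref{le:induced} applies, with $M=\epsilon$, to
$$\Ind_BY=X*\CF_i\qquad\text{and}\qquad\Ind_{B^c}Y=\CF_i*X.$$
The only possible value of $\eps(C)$ in $(0,\epsilon]$ is $\epsilon$, and it
requires $C^c$ to be a single element. So for both objects, $\eps(C)$ can be
positive only when $C$ is conjugate to $B$.

The inverse of the counit $\Res^0_B(\CF_i*X)\to Y$ gives by adjunction a map
$X*\CF_i\to\CF_i*X$. It becomes an isomorphism after applying $\Res_B^0$. So its
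cone lies in $\CD_{\beta+\alpha_i}$.

Let $Z\in\CD_{\beta+\alpha_i}$. We have $\Res^0_BZ=0$, so Lemma
\ref{le:adjoint} gives
$$R\Hom(X*\CF_i,Z)=0\qquad\text{and}\qquad R\Hom(Z,\CF_i*X)=0.$$
The first vanishing shows that the cone is $\pr(\CF_i*X)=F_iX$, and that the
triangle is functorial. The second one, together with Lemma \ref{le:adjoint}
for the subset $\{t\}$, gives up to shifts of grading
$$R\Hom(Z,F_iX)\simeq R\Hom(Z,X*\CF_i)[1]\simeq
R\Hom(\Res^0_{\{t\}}Z,\BC[x_t]\boxtimes X)[1].$$
The object $\Res^0_{\{t\}}Z$ is supported at $x_t=0$. By local duality on the
affine line, the last term is $R\Hom(E_iZ,X)$.
\end{proof}

\begin{lemma}
\label{le:commutator}
Put $k=\langle\lambda-\beta,\alpha_i^\vee\rangle$. There is an integer $e$ such
that, on $K_0(\CC_\beta)$,
$$[E_jF_i]=q^e[F_iE_j]+\delta_{ij}\frac{1-q_i^{2k}}{1-q_i^2}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{le:injective}, it is enough to compare characters. Keep the
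notation of the previous proof, and put
$$f=\ch X,\qquad g=\prod_{b\in B}\zeta(t,b),\qquad g'=\prod_{b\in B}\zeta(b,t).$$
The definition of $\zeta$ shows that $g/g'\to q_i^k$ as $z_t\to0$. It also shows
that $g'/g\to q_i^k$ and $q^{-c}\delta_{\{t\}}^{-1}g\to1$ as $z_t\to\infty$. In
the triangle of Lemma \ref{le:triangle}, the leading terms at $z_t=0$ cancel.
This determines the shift, and we obtain
$$\ch F_iX=\sum_{w\in W/W_L}w\bigl(f\cdot(g-q_i^kg')\bigr).$$

Apply (\ref{eq:chE}) to an element $s$ of colour $j$. There is a term with
$w(t)=s$ only when $i=j$, and it contributes $f\cdot(1-q_i^{2k})/(1-q_i^2)$. In
the other terms, $s$ is one of the variables of $f$. As $z_s\to\infty$, we have
$\zeta(s,t)/\zeta(t,s)\to q_i^{a_{ij}}$, while $\zeta(t,s)$ is asymptotic to a
power of $q$ times the factor of $\delta_{\{s\}}$ involving $t$. Since
$k+a_{ij}=\langle\lambda-\beta+\alpha_j,\alpha_i^\vee\rangle$, these terms add
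up to a power of $q$ times $\ch F_iE_jX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2rep}]
The functor $F_i$ is both left and right adjoint to the $t$-exact functor
$E_i$, so it is $t$-exact. On the categories $\Lambda_\beta\mModgr$, these
functors are given by graded bimodules, and $x$, $\tau$ and the adjunctions are
given by homogeneous maps. So we can check the axioms after forgetting the
$\BZ$-grading, which sets $q=1$ in the Grothendieck groups.

Lemma \ref{le:commutator} then gives the commutation relations of $\Gk$. The
functors $E_i$ are clearly locally nilpotent. Given $X\in\CC_\beta$, the object
$F_iX$ has finite length, so it is killed by some $x^r$. The quotient of the
nil affine Hecke algebra on $m$ strands by the $r$-th power of one variable is
zero for $m>r$, hence $F_i^{r+1}X=0$. So the Grothendieck group is an
integrable representation of $\Gk$.

We now have an abelian category of finite length with a weight decomposition,
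exact biadjoint functors, an action of quiver Hecke algebras, and an integrable
action on the Grothendieck group. By \cite[Theorem 5.27]{Rou1}, such data form
a $2$-representation.

The object $\one$ is projective and of highest weight $\lambda$, and its
endomorphism ring is $\BC$. The $F_i$ preserve projective objects, since they
have exact right adjoints. The full subcategory generated by such a highest
weight object is the simple $2$-representation of highest weight $\lambda$
\cite[\S 5.1]{Rou1}. The latter is given by the cyclotomic quotients
\cite{KaKa,We}, \cite[\S 4]{Rou2}.
\end{proof}

By \cite{ChRou}, the simple $\Lambda_\beta$-modules, up to shift, therefore
carry a crystal structure, and the reflections of the Weyl group of $\Gk$ lift
to derived equivalences between the algebras $\Lambda_\beta$.

\subsection{Hecke correspondences}
The functors $F_i$ have the expected description on the varieties $\CX_\beta$.
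As in the proof of Lemma \ref{le:adjoint}, a module induced from $A_\Gp$ is,
up to a twist by a line, a coinduced module. Its image under $\Phi$ is filtered
by the exterior degree, and the associated graded is the Koszul complex of
$N_\Gp\subset N$. So it is a resolution of a direct image along that inclusion.
Hence $\Phi$ takes $\Ind_B$ to the pullback along
$\Gp\times N_\Gp\to\Gl\times N_\Gl$, twisted by a line bundle, followed by the
direct image to $\Gg\times N$.

In particular, $\Phi(X*\CF_i)$ is supported on unstable points. By Lemma
\ref{le:triangle}, the factorizations $\Phi(F_iX)$ and $\Phi(\CF_i*X)$ agree on
$\CX_{\beta+\alpha_i}$. Thus $F_i$ is given, up to a line bundle, by the
correspondence of stable representations with a one-dimensional
subrepresentation at the vertex $i$.

\subsection{Examples}
Let $\Gk=\Gsl_2$, with a single arrow and $Q_h=u^n$. A point of $\CX_{d\alpha}$
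is an endomorphism $x$ of $\BC^d$ with a cyclic vector $a'$ and a covector $a$.
It is determined by the numerator and the denominator of $a(z-x)^{-1}a'$, that
is, by a based quasi-map of degree $d$. The potential $ax^na'$ and the
correspondence above are those of \cite{Rou3}, with the deformation parameters
set to zero.

Take instead two arrows with $m_h=1$, and $\beta=\alpha$, so that
$\CM(\beta,\lambda)=T^*\mathbf{P}^1$. The category $\CC_\alpha$ consists of the
$A$-modules concentrated in two consecutive weights. So $\Lambda_\alpha$ can be
taken to be the algebra of dimension $8$ with two vertices, arrows $a_1,a_2$ in
one direction and $a'_1,a'_2$ in the other, and relations
$a_ka'_l=\delta_{kl}x$ and $a'_la_k=\delta_{kl}x$ at the respective vertices. It
is Koszul dual to the endomorphism algebra of $\CO\oplus\CO(1)$. The cyclotomic
algebra $\BC[x]/(x^2)$ only sees one of its two simple modules.

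\end{document}
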